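\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^{n-1}}
\def\1{{\bf 1}}
\def\d{\mathrm{d}}
\def\nab{\nabla}
\def\om{\omega}
\def\vep{\varepsilon}
\def\pa{\partial}
\def\K{\mathcal{K}}
\def\H{\mathcal{H}}
\def\Sr{\Sigma_{\rm reg}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent{\it -- #1}\par\nopagebreak\smallskip}

\begin{document}

\title{On the Singular Set of Optimal Transports onto Non-convex Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

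\begin{abstract}
We describe the singular set of the optimal transport from a convex domain onto an arbitrary polyhedron in $\R^n$.
First, we show that the inverse transport is H\"older continuous at every point with every exponent less than one whenever the target is a finite union of convex sets.
Second, for smooth densities, we prove that the singular set is a smooth hypersurface outside of a relatively closed set of Hausdorff dimension at most $n-2$, and that the transport is smooth up to this hypersurface from either side.
The bound $n-2$ is sharp.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ and $g$ be positive densities of equal mass on two bounded, open sets $X,Y \subset \R^n$, $n \geq 2$.
The optimal transport taking $f$ to $g$ is the solution to
\[
\min \bigg\{ \int_X |x-T(x)|^2 f(x) \, \d x : T_{\#} f = g \bigg\}.
\]
By Brenier's theorem (\cite{B}), it exists, is unique, and is the gradient of a convex function $u$.
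Smooth densities need not produce a smooth potential.
When $f$ and $g$ are smooth, we call the complement in $X$ of the largest open set on which $u$ is smooth the {\it singular set}, and denote it by $\Sigma$.

Caffarelli proved that $\Sigma$ is empty if $Y$ is convex (\cite{C1}).
If $X$ is convex too, then $\nab u$ is H\"older continuous up to the boundary (\cite{C2}), and any exponent less than one will do (\cite{SY,CT}).
A non-convex target, however, can tear the source apart.
This happens for Caffarelli's dumbbell (\cite{C1}), and Jhaveri showed that an arbitrarily shallow triangular notch in one side of a square is already enough (\cite{J}).
In such examples, one expects $\Sigma$ to look like a crack: a smooth hypersurface across which $\nab u$ jumps, with tips and junctions confined to codimension two.
Let us recall how much of this picture has been established.
Without any convexity assumption:
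\begin{itemize}
\item[-] $\Sigma$ has measure zero (\cite{F1,FK,DF,GO}).
\item[-] If $X$ and $Y$ are smooth, then $\Sigma$ has Hausdorff dimension at most $n-1$ (\cite{CLLLW}).
\end{itemize}
When $X$ is convex:
\begin{itemize}
\item[-] If $Y$ consists of suitably separated convex components, then the interfaces between their preimages are $C^{1,\alpha}$ submanifolds (\cite{KM}). Higher regularity is known for two components (\cite{CL}).
\item[-] If $n=2$ and $Y$ is a polygon, then $\Sigma$ is a smooth curve away from finitely many points (\cite{CLL}).
\end{itemize}
The last result leaves open the case of polyhedra in higher dimensions, where a new difficulty appears.
A polygon has finitely many corners, but the edges of a polyhedron are sets of positive dimension, and their images under the inverse transport have to be measured.
To see that these images have codimension two, one needs an almost Lipschitz estimate for an optimal transport defined on a non-convex domain.
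The estimates in print for such transports are much weaker, even on polygons (\cite{HL}; see also \cite{MR}).

In this paper, we establish the expected picture, in every dimension, for convex sources and all polyhedral targets.
First, we study the inverse transport when $Y$ is any finite union of convex sets and the densities are continuous.
We show that it is H\"older continuous at every point with every exponent less than one, so that it cannot increase Hausdorff dimension (Theorem~\ref{thm: almost Lip}).
Re-entrant corners, however sharp, therefore do less damage than a smooth concave boundary, for which this estimate is false.
We deduce that each subdifferential of $u$ is a polytope that touches $\overline{Y}$ only at its vertices (Theorem~\ref{thm: polytope}).
Second, we prove our main result, Theorem~\ref{thm: main}: for smooth densities, $\Sigma$ is the closure of a smooth hypersurface, it differs from this hypersurface by a set of dimension at most $n-2$, and $u$ is smooth up to this hypersurface from both sides.
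Besides polyhedra, the theorem covers targets with curved convex faces, such as finite unions of balls and the dumbbell.
Targets with concave faces are not covered.

Our starting point is the monotonicity formula of Collins and Tong (\cite{CT}), which was inspired by \cite{KMW}.
They prove it for pairs of convex domains, by approximating with smooth solutions.
Here, the transport is discontinuous, so we derive a version of their formula ray by ray.
This derivation shows that jumps contribute with the favorable sign and that it suffices for the target to be star-shaped near the base point.
The price is an error from the mass sent to distant parts of $Y$.
We show that this error is negligible at the extreme points of the subdifferentials of $u$, and convexity then carries the estimate to all other points.
The idea of writing $u$ locally as the maximum of two potentials comes from \cite{CM,KM,CL}.
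In passing from almost Lipschitz estimates to smoothness, we follow the general scheme of \cite{CLW,CL} and use a reflection, as in \cite{CF,J}.

\section{Transports from Non-convex Domains}

\begin{definition}
We call $Y$ {\it polyconvex} if it is the interior of $\overline{Y}_1 \cup \dots \cup \overline{Y}_N$ for some non-empty, bounded, open, convex sets $Y_i$, its {\it pieces}.
If the pieces can be chosen to be polytopes, we call $Y$ a {\it polyhedron}.
\end{definition}

The pieces may overlap, touch, or lie apart.
From now on, $X$ is a bounded, open, convex set, $Y$ is polyconvex, and $f \in C(\overline{X})$ and $g \in C(\overline{Y})$ are positive and have equal mass.
The letters $C$ and $c$ stand for positive constants whose values may vary.

The potential $u$ is Lipschitz in $X$.
We extend it by continuity to $\overline{X}$ and by $+\infty$ elsewhere, and we let $v := u^\ast$ be its Legendre transform.
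Then, $v$ is a Lipschitz, convex function on $\R^n$, $x \in \pa v(y)$ if and only if $y \in \pa u(x)$, and $\nab v$ is the optimal transport taking $g$ to $f$.
For every Borel set $E$, the set $\pa v(E) \subset \overline{X}$ agrees with $(\nab u)^{-1}(E)$ up to a null set.
Hence,
\begin{equation}
\label{eqn: mass}
c|E \cap Y| \leq |\pa v(E)| \leq C|E \cap Y|.
\end{equation}
By Alexandrov's theorem and \eqref{eqn: mass}, for almost every $x \in X$, $u$ is twice differentiable at $x$ and $v$ is twice differentiable at $\nab u(x)$.
At such points,
\begin{equation}
\label{eqn: inverse}
\nab v(\nab u(x)) = x \qquad\text{and}\qquad D^2v(\nab u(x)) = [D^2u(x)]^{-1}.
\end{equation}

\subsection{Almost Lipschitz Continuity.}

\begin{theorem}
\label{thm: almost Lip}
The function $v$ is of class $C^1(\R^n)$, and given any $y_0 \in \R^n$ and $\vep \in (0,1)$, there exists a constant $C$, which may depend on $y_0$ and $\vep$, such that
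\[
|\nab v(y) - \nab v(y_0)| \leq C|y-y_0|^{1-\vep} \qquad \forall y \in \R^n.
\]
In particular, $\dim_{\H} \nab v(E) \leq \dim_{\H} E$ for every $E \subset \R^n$.
\end{theorem}

\begin{remark}
One cannot take $\vep = 0$, even when $X$ and $Y$ are convex polygons (\cite{CT}).
Nor can polyconvexity be replaced by smoothness.
The optimal transport taking the annulus $\{1 < |y|^n < 2\}$ to $B_1$, with constant densities, is $(|y|^n-1)^{1/n}y/|y|$, and its H\"older exponent on the inner sphere is $1/n$.
\end{remark}

We say that $y_0$ is {\it extremal} if $v$ is not affine on any segment centered at $y_0$.
Theorem~\ref{thm: almost Lip} follows from a two-sided estimate at extremal points.

\begin{proposition}
\label{prop: round}
Let $\K$ be a compact set of extremal points.
Suppose that there exists a $\rho > 0$ such that, for every $y_0 \in \K$, the set $\overline{Y} \cap B_\rho(y_0)$ is star-shaped with respect to $y_0$ or empty.
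Then, $v$ is differentiable at each point of $\K$, and given $\vep \in (0,1)$, there exist $C,c > 0$ such that, for all $y_0 \in \K$,
\begin{align}
\label{eqn: upper}
v(y_0+z) - v(y_0) - \nab v(y_0) \cdot z &\leq C|z|^{2-\vep} \qquad \forall z \in \R^n,\\
\label{eqn: lower}
v(y_0+z) + v(y_0-z) - 2v(y_0) &\geq c|z|^{2+\vep} \qquad \forall z \in \overline{B}_1.
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm: almost Lip}]
Let $x_0 \in \pa v(y_0)$.
The closed, convex set $\pa u(x_0)$ contains no line, as $X$ is open.
So, the face of $\pa u(x_0)$ whose relative interior contains $y_0$ has an extreme point $y_1$ (\cite[Section~18]{R}), and we can write
\[
y_0 = \lambda y_1 + (1-\lambda)y_2 \qquad\text{with}\qquad \lambda \in (0,1] \quad\text{and}\quad y_2 \in \pa u(x_0).
\]
Any segment centered at $y_1$ on which $v$ is affine lies in $\pa u(x_0)$.
Hence, $y_1$ is extremal.
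Also, $\overline{Y} \cap B_\rho(y_1)$ is star-shaped with respect to $y_1$ (or empty) as soon as $B_\rho(y_1)$ misses those $\overline{Y}_i$ that do not contain $y_1$.
Thus, Proposition~\ref{prop: round} applies with $\K = \{y_1\}$.

After subtracting an affine function, $v \geq 0$ and $v$ vanishes at $y_0$, $y_1$, and $y_2$.
Then,
\[
0 \leq v(y_0+z) \leq \lambda v(y_1 + z/\lambda) \leq C|z|^{2-\vep}.
\]
By convexity, every subgradient of $v$ at $y_0+z$ has length at most $C|z|^{1-\vep}$.
In particular, $v$ is differentiable everywhere, and hence of class $C^1$.

Finally, any set $E$ is a countable union of sets on which $\nab v$ is uniformly H\"older continuous with exponent $1-\vep$.
So, $\dim_{\H} \nab v(E) \leq (\dim_{\H} E)/(1-\vep)$ for every $\vep$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: round}]
Fix $y_0 \in \K$.
Below, ``uniformly'' means uniformly with respect to $y_0$.
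Translating $Y$ and adding a constant to $u$, we can assume that $y_0 = 0$ and $\min u = 0$.
Set
\[
S_h := \{ u \leq h \} \qquad\text{and}\qquad Q_h := \{ y : |y \cdot (x-x')| \leq h \ \ \forall x,x' \in S_h \},
\]
and let $r_h$ be the inradius of $S_h$.
Notice that $S_0 = \pa v(0)$.
Since $u$ is Lipschitz on $\overline{X}$, we have that $|S_h| \geq ch^n$ for $h \leq 1$, uniformly.

\step{Step 1: Most of a small section is sent close to the origin.}

Let $x_0 \in S_0$.
If $u(x) = \lambda h$ with $\lambda \geq 1$, then $x_0 + (x-x_0)/\lambda \in S_h$.
Hence,
\begin{equation}
\label{eqn: polar}
|y \cdot (x-x_0)| \leq \max\{h,u(x)\} \qquad \forall y \in Q_h,\ \forall x \in \overline{X}.
\end{equation}
It follows that $v(y) + v(-y) - 2v(0) \leq 2h$ on $Q_h$.
As $\K$ is a compact set of extremal points,
\begin{equation}
\label{eqn: Q shrinks}
\diam Q_h \to 0 \quad\text{uniformly as}\quad h \to 0.
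\end{equation}

By John's lemma, $S_h$ contains an ellipsoid $\mathcal{E}$ whose $n$-fold concentric dilation contains $S_h$.
Because $0 \leq u \leq h$ on $\mathcal{E}$, the map $\nab u$ sends the concentric half of $\mathcal{E}$ into $4nQ_h$.
Also, $|Q_h| \leq Ch^n/|\mathcal{E}|$.
So, by \eqref{eqn: mass},
\begin{equation}
\label{eqn: volume}
|S_h| \leq C|Y \cap 4nQ_h| \qquad\text{and}\qquad |S_h| \leq Ch^{n/2}.
\end{equation}
Considering the shortest axis of $\mathcal{E}$, we also find that
\begin{equation}
\label{eqn: inradius}
\frac{h}{r_h} \leq C\diam Q_h \qquad\text{and}\qquad |S_h| \leq Cr_h(\diam S_h)^{n-1}.
\end{equation}
On any segment in $S_h$, the total variation of $u$ is at most $2h$.
Therefore,
\[
\int_{S_h} |\nab u| \, \d x \leq nh\H^{n-1}(\pa S_h) \leq n^2\frac{h}{r_h}|S_h|.
\]
Combining this with \eqref{eqn: Q shrinks} and \eqref{eqn: inradius}, we see that, for any fixed $\rho > 0$,
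\begin{equation}
\label{eqn: far}
\frac{|S_h \cap \{ |\nab u| \geq \rho \}|}{|S_h|} \to 0 \quad\text{uniformly as}\quad h \to 0.
\end{equation}

\step{Step 2: Differentiability.}

This step is a variant of the localization argument of \cite{C1,C2}.
By \eqref{eqn: Q shrinks} and \eqref{eqn: volume}, there is a piece $Y_i$ with $0 \in \overline{Y}_i$ such that, along a sequence $h \to 0$, the sets
\[
A_h := \frac{1}{16n}\big(\overline{Y}_i \cap 4nQ_h\big) \subset \frac{1}{4}Q_h
\]
satisfy $|A_h| \geq c|S_h|$.
Suppose that $S_0$ is not a point.
Choose $e \in Y_i$ so that $x \mapsto e \cdot x$ is not constant on $S_0$.
Let $x_0$ and $x_1$ be points of $S_0$ where this function attains its maximum and minimum respectively, and set $\ell := e \cdot (x_0-x_1) > 0$.

Fix an integer $m$.
For $h$ small, the translates
\[
A_h + \frac{jh}{\ell}e, \qquad j = 1, \dots, m,
\]
lie in $\overline{Y}_i$, by convexity.
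They are disjoint, as $|y \cdot (x_0-x_1)| \leq h/4$ on $A_h$.
Let $y$ belong to one of them and $x \in \pa v(y)$.
As $h \to 0$, we have that $\dist(x,S_0) \to 0$ independently of these choices, and so $e \cdot (x-x_0) \leq o(1)$.
Using \eqref{eqn: polar},
\[
u(x) \leq y \cdot (x-x_0) \leq \frac{1}{4}\max\{h,u(x)\} + o(h).
\]
Thus, $x \in S_h$ once $h$ is small.
By \eqref{eqn: mass}, $m|A_h| \leq C|S_h|$, which is impossible for $m$ large.

Hence, $v$ is differentiable at every point of $\K$.
By compactness, it follows that $\diam S_h \to 0$ uniformly.
Translating $X$, we now assume that $S_0 = \{0\}$.
Then, $u,v \geq 0$ and $u(0) = v(0) = 0$.

\step{Step 3: Polar coordinates.}

Let $(w,\Omega)$ be either $(u,\overline{X})$ or $(v,\overline{Y} \cap B_\rho)$.
In both cases, $\Omega$ is star-shaped with respect to the origin.
Define, almost everywhere in $\Omega$,
\[
\psi(z) := z \cdot \nab w(z) \qquad\text{and, where $\psi > 0$,}\qquad k(z) := 1 + \frac{D^2w(z)z \cdot z}{\psi(z)}.
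\]
For $\om \in \Sp$ and $s \in \R$, let $w_\om(t) := w(t\om)$ and
\[
R(s,\om) := \sup \{ t > 0 : t\om \in \Omega \text{ and } t w_\om'(t^-) \leq e^s \},
\]
with $\sup \emptyset := 0$.
Up to a null set, $\{ \psi \leq e^s \} = \{ t\om : 0 < t < R(s,\om) \}$.
Since $w_\om'$ is nonnegative and nondecreasing,
\[
R(s,\om) \leq R(s',\om) \leq e^{s'-s}R(s,\om) \qquad \forall s \leq s'.
\]
So, $R$ is locally Lipschitz in $s$, and $\pa_s R = aR$ for some function $a = a(s,\om)$ with values in $[0,1]$.
(We set $a := 0$ where $R = 0$. Notice that $R$ is constant in $s$ while $e^s$ crosses a jump of $tw_\om'$.)
Substituting $t = R(s,\om)$ in polar coordinates gives
\begin{equation}
\label{eqn: coarea}
\int_{\Omega \cap \{\psi > 0\}} G \, \d z = \int_\R \int_{\Sp} G(R\om)\, a R^n \, \d\om \, \d s
\end{equation}
for every Borel function $G \geq 0$.

Applying \eqref{eqn: coarea} to the indicator function of a null set, we see that $w$ is twice differentiable at $R\om$ for almost every $(s,\om)$ with $a > 0$.
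For such a pair, $R\om$ is not the endpoint of its ray in $\Omega$.
So, $e^{s'}/R(s',\om)$ is a subgradient of $w_\om$ at $R(s',\om)$ for all $s'$ near $s$.
Differentiating this relation at $s' = s$, we find that
\begin{equation}
\label{eqn: a is 1/k}
\psi(R\om) = e^s \qquad\text{and}\qquad k(R\om) = \frac{1}{a} \qquad\text{almost everywhere in } \{a > 0\}.
\end{equation}

We keep the symbols $\psi$, $k$, $R$, and $a$ for $(u,\overline{X})$ and add a star for $(v,\overline{Y} \cap B_\rho)$.
Let
\[
D_s := \{ t\om : 0 \leq t \leq R(s,\om) \} \qquad\text{and}\qquad V(s) := |D_s| = \frac{1}{n}\int_{\Sp} R^n \, \d\om.
\]
As $u(x) \leq x \cdot \nab u(x) \leq u(2x)$, and likewise for one-sided radial derivatives,
\begin{equation}
\label{eqn: D vs S}
\frac{1}{2}S_{e^s} \subset D_s \subset S_{e^s}.
\end{equation}
Finally, let $\langle \cdot \rangle$ denote the average over $\Sp$ with respect to the probability measure $R^n\d\om/(nV)$, so that
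\begin{equation}
\label{eqn: V'}
(\log V)' = n\langle a \rangle.
\end{equation}

\step{Step 4: Almost monotonicity.}

We claim that
\begin{equation}
\label{eqn: mean}
\frac{1}{T}\int_{-T}^0 \langle |2a-1| \rangle \, \d s \to 0 \quad\text{uniformly as}\quad T \to \infty.
\end{equation}
Fix $\tau > 0$.
Since $\diam S_h \to 0$, we can decrease $\rho$ and choose $s_0 < 0$, both uniformly, so that
\[
\kappa \leq \frac{f(x)}{g(y)} \leq (1+\tau)\kappa \qquad \forall x \in S_{e^{s_0}},\ \forall y \in \overline{Y} \cap B_\rho
\]
for some $\kappa = \kappa(y_0) > 0$.
Let $b := a$ where $a > 0$ and $|\nab u(R\om)| < \rho$, and let $b := 0$ elsewhere.

Let $y = \nab u(x) \in B_\rho$ and $\psi(x) > 0$.
By \eqref{eqn: inverse}, for almost every such $x$, we have that $\psi^\ast(y) = x \cdot y = \psi(x)$.
Moreover, by the Cauchy-Schwarz inequality,
\[
(k(x)-1)(k^\ast(y)-1) = \frac{(D^2u(x)x \cdot x)([D^2u(x)]^{-1}y \cdot y)}{(x \cdot y)^2} \geq 1.
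\]
That is, $k^\ast(y) \geq k(x)/(k(x)-1)$.
Let $\varphi \geq 0$ be a Borel function supported in $(-\infty,s_0]$.
Using \eqref{eqn: coarea} and \eqref{eqn: a is 1/k} for $u$, then the transport condition, and then \eqref{eqn: coarea} and \eqref{eqn: a is 1/k} for $v$, we deduce that
\[
\begin{split}
\kappa\int_\R \varphi(s) \int_{\Sp} \frac{b}{1-b}R^n \, \d\om \, \d s
&= \kappa\int_{\{\psi > 0,\, |\nab u| < \rho\}} \frac{k}{k-1}\,\varphi(\log \psi) \, \d x\\
&\leq \int_{Y \cap B_\rho \cap \{\psi^\ast > 0\}} k^\ast \varphi(\log \psi^\ast) \, \d y
\leq \int_\R \varphi(s) \int_{\Sp} (R^\ast)^n \, \d\om \, \d s.
\end{split}
\]
The last inner integral equals $n|Y \cap B_\rho \cap \{\psi^\ast \leq e^s\}|$, which is at most $n(1+\tau)\kappa V(s)$ by the transport condition.
As $\varphi$ is arbitrary,
\begin{equation}
\label{eqn: key}
\bigg\langle \frac{b}{1-b} \bigg\rangle \leq 1 + \tau \qquad\text{for almost every } s \leq s_0.
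\end{equation}

Now, set $\eta := \langle a-b \rangle \geq 0$.
From \eqref{eqn: V'}, \eqref{eqn: key}, and the identity
\[
\frac{b}{1-b} = 4b - 1 + \frac{(2b-1)^2}{1-b},
\]
we obtain
\begin{equation}
\label{eqn: monotonicity}
\langle (2b-1)^2 \rangle \leq -\frac{4}{n}\frac{\d}{\d s}\log\big(e^{-ns/2}V(s)\big) + \tau + 4\eta.
\end{equation}
The quantity $e^{-ns/2}V(s)$ is the one considered in \cite{CT}.
It is bounded from above, by \eqref{eqn: volume} and \eqref{eqn: D vs S}, and $V(s_0)$ is uniformly bounded from below.
Moreover, by \eqref{eqn: coarea}, \eqref{eqn: D vs S}, and \eqref{eqn: far},
\[
\int_{s-1}^s \eta \leq \frac{|S_{e^s} \cap \{|\nab u| \geq \rho\}|}{nV(s-1)} \leq C\frac{|S_{e^s} \cap \{|\nab u| \geq \rho\}|}{|S_{e^s}|} \to 0 \quad\text{uniformly as}\quad s \to -\infty.
\]
Thus, integrating \eqref{eqn: monotonicity},
\[
\frac{1}{T}\int_{-T}^{s_0} \langle (2b-1)^2 \rangle \, \d s \leq \tau + o(1).
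\]
Since $\langle |2a-1| \rangle \leq \langle |2b-1| \rangle + 2\eta$, the average in \eqref{eqn: mean} is at most $\tau^{1/2} + o(1)$.
This average does not depend on $\tau$ or $\rho$, and the claim follows.

\step{Step 5: The shape of the sections.}

Let $d(s) := \diam S_{e^s}$ and
\[
M(s) := \int_{D_s} |x|^2 \, \d x = \frac{1}{n+2}\int_{\Sp} R^{n+2} \, \d\om.
\]
By \eqref{eqn: D vs S} and the convexity of $S_{e^s}$, we have that $R \leq d$ and $cd^2V \leq M \leq d^2V$.
Hence,
\[
\bigg|M' - \frac{n+2}{2}M\bigg| \leq \int_{\Sp} \bigg|a - \frac{1}{2}\bigg|R^{n+2} \, \d\om \leq CM\langle |2a-1| \rangle.
\]
Together with \eqref{eqn: V'} and \eqref{eqn: mean}, this shows that, uniformly as $s \to -\infty$,
\[
\log V(s) = \frac{n}{2}s + o(|s|) \qquad\text{and}\qquad \log M(s) = \frac{n+2}{2}s + o(|s|).
\]
In other words, $|S_h| = h^{n/2+o(1)}$ and $\diam S_h = h^{1/2+o(1)}$.
Recalling \eqref{eqn: inradius}, for every $\vep \in (0,1/2)$,
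\[
\diam S_h \leq Ch^{1/2-\vep} \quad \forall h > 0 \qquad\text{and}\qquad r_h \geq ch^{1/2+\vep} \quad \forall h \in (0,1].
\]
The first inequality says that $u(x) \geq c|x|^{2/(1-2\vep)}$, and so $v(z) \leq C|z|^{2/(1+2\vep)}$.
For the second, observe that
\[
v(z) + v(-z) \geq 2r_h|z| - 2h.
\]
Taking $h$ to be a small multiple of $|z|^{2/(1-2\vep)}$, we find that $v(z) + v(-z) \geq c|z|^{2/(1-2\vep)}$ for $|z| \leq 1$.
As $\vep$ is arbitrary, \eqref{eqn: upper} and \eqref{eqn: lower} hold.
\end{proof}

\subsection{Subdifferentials.}
A priori, a segment on which $v$ is affine might graze $\overline{Y}$ or run along $\pa Y$.
Theorem~\ref{thm: almost Lip} rules this out.

\begin{theorem}
\label{thm: polytope}
Every point of $\overline{Y}$ is extremal.
Consequently, $v$ is strictly convex on every convex subset of $\overline{Y}$, and for every $x \in X$, the set $\pa u(x)$ is a convex polytope with at most $N$ vertices that meets $\overline{Y}$ precisely at its vertices.
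\end{theorem}

\begin{proof}
Suppose that $y_0 \in \overline{Y}$ is not extremal.
After translating and subtracting an affine function, $y_0 = 0$, $v \geq 0$, and $v(\pm e) = 0$ for some $e \neq 0$.
By convexity and Theorem~\ref{thm: almost Lip},
\[
\pm\frac{1}{2}\nab v(z) \cdot e \leq v\Big(z \pm \frac{e}{2}\Big) \leq \frac{1}{2}v(2z) \leq C|z|^{2-\vep}.
\]
So, $\nab v(B_r)$ lies in the intersection of a ball of radius $Cr^{1-\vep}$ and a slab of width $Cr^{2-\vep}$.
On the other hand, the origin belongs to the closure of a piece.
By \eqref{eqn: mass}, for $r \leq 1$,
\[
cr^n \leq |Y \cap B_r| \leq C|\nab v(B_r)| \leq Cr^{n+1-n\vep}.
\]
If $n\vep < 1$, this fails for small $r$.

Now, let $x \in X$.
The set $\pa u(x)$ is the convex hull of limits of gradients of $u$ (\cite[Theorem~25.6]{R}), so its extreme points lie in $\overline{Y}$.
Conversely, as $v$ is affine on $\pa u(x)$, every point of $\pa u(x) \cap \overline{Y}$ is an extreme point of $\pa u(x)$, and each $\overline{Y}_i$ contains at most one of them.
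\end{proof}

\section{Transports onto Non-convex Domains}

In this section, we also assume that $f$ and $g$ are restrictions of smooth functions on $\R^n$.
Since $v \in C^1(\R^n)$, the transport condition says that
\begin{equation}
\label{eqn: MA}
\det(D^2 v) = \frac{g}{f \circ \nab v}\1_Y \quad\text{in}\quad \R^n
\end{equation}
in the Alexandrov sense.
We begin by locating the singular set.

\begin{lemma}
\label{lem: Sigma}
The map $\nab v$ is a smooth diffeomorphism from $Y$ onto $X \setminus \Sigma$, and $\Sigma$ is the closure in $X$ of the set of points at which $u$ is not differentiable.
If $y \notin Y$ and $\nab v(y) \in X$, then $\nab v(y) \in \Sigma$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm: polytope}, $v$ is a locally strictly convex solution of \eqref{eqn: MA} in $Y$.
So, by Caffarelli's interior regularity theory (see \cite[Chapter~4]{F2}), $v$ is smooth and $D^2v > 0$ in $Y$.
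Hence, $\nab v(Y)$ is an open subset of $X$ in which $u$ is smooth, and $\pa u(\nab v(y)) = \{y\}$ for all $y \in Y$.
Conversely, suppose that $u$ is differentiable in an open set $U \subset X$.
Then, $\nab u$ is continuous in $U$, and it is injective there, as $\nab v \circ \nab u$ is the identity.
By invariance of domain, $\nab u(U)$ is an open subset of $\overline{Y}$, and thus of $Y$.
So, $U \subset \nab v(Y)$.
All three statements follow.
\end{proof}

\begin{definition}
A point $y \in \pa Y$ is a {\it face point} if there is a ball $B$ centered at $y$ such that $Y \cap B$ is convex and $\pa Y \cap B$ is a smooth hypersurface.
The remaining points of $\pa Y$ form the {\it edge set} of $Y$.
\end{definition}

The edge set of a polyhedron lies in finitely many affine subspaces of dimension $n-2$.
If the pieces of $Y$ are smooth, then the edge set lies in the union of the sets $\pa Y_i \cap \pa Y_j$, $i \neq j$.

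\begin{theorem}
\label{thm: main}
Let $X \subset \R^n$ be a bounded, open, convex set, and let $Y$ be a polyhedron or, more generally, a polyconvex set whose edge set has Hausdorff dimension at most $n-2$.
Let $f \in C^\infty(\overline{X})$ and $g \in C^\infty(\overline{Y})$ be positive and have equal mass, and let $\nab u$ be the optimal transport taking $f$ to $g$.
Then, the singular set $\Sigma$ has a relatively open, dense subset $\Sr$ such that:
\begin{itemize}
\item[(i)] $\Sr$ is a $C^\infty$ hypersurface, $u$ is of class $C^\infty$ up to $\Sr$ from each side, and $\nab u$ has a non-zero jump at each point of $\Sr$.
\item[(ii)] $\dim_{\H}(\Sigma \setminus \Sr) \leq n-2$.
\end{itemize}
\end{theorem}

\begin{remark}
The bound in (ii) is sharp.
Let $X := (-1,1)^n$ and $u(x) := |x|^2/2 + |x_1| + |x_2|$.
Then, $\nab u$ is the optimal transport taking $X$ to a union of four boxes, with constant densities, and $\Sigma = X \cap \{x_1x_2 = 0\}$ is not a manifold near any point of $\{x_1 = x_2 = 0\}$.
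We do not know whether $\H^{n-2}(\Sigma \setminus \Sr)$ is always locally finite.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
If $x \in \Sigma$, then all the vertices of $\pa u(x)$ lie on $\pa Y$, by Theorem~\ref{thm: polytope} and Lemma~\ref{lem: Sigma}.
Let $\Sr$ be the set of $x \in \Sigma$ for which $\pa u(x)$ has at most two vertices and each of them is a face point.

\step{Step 1: Two phases.}

Let $x_0 \in \Sr$, and let $y_i$ be the vertices of $\pa u(x_0)$.
Choose $\rho \in (0,1)$ so that the sets $K_i := \overline{Y} \cap \overline{B}_{3\rho}(y_i)$ are convex and disjoint and $\pa Y \cap K_i$ consists of face points.
By Theorem~\ref{thm: polytope} and the upper semicontinuity of $\pa u$, there is a ball $U \subset X$ centered at $x_0$ such that, for $x \in U$, every vertex of $\pa u(x)$ lies in some $B_\rho(y_i)$.
Define
\[
u_i(x) := \max_{y \in K_i} \{ x \cdot y - v(y) \}.
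\]
Since $v$ is strictly convex on $K_i$, the maximizer is unique.
So, $u_i \in C^1(\R^n)$, and this maximizer is $\nab u_i(x)$.
Furthermore, $u_i(x) \leq u(x)$, with equality if and only if $\pa u(x)$ has a vertex in $K_i$; this vertex is then $\nab u_i(x)$.
Hence, $u = \max_i u_i$ in $U$.

By Lemma~\ref{lem: Sigma}, $u$ is not of class $C^1(U)$.
Thus, $\pa u(x_0)$ has exactly two vertices, $y_1$ and $y_2$, and
\[
\Sigma \cap U = \{ u_1 = u_2 \} \cap U.
\]
This is a $C^1$ hypersurface with normal $\nab u_2 - \nab u_1 \neq 0$.
At each of its points, $\pa u = [\nab u_1, \nab u_2]$.
In particular, $\Sigma \cap U \subset \Sr$, and $\Sr$ is relatively open in $\Sigma$.

\step{Step 2: The size of $\Sigma \setminus \Sr$.}

If $x \in \Sigma \setminus \Sr$, then either $\pa u(x)$ has dimension at least two or $x$ lies in the image of the edge set under $\nab v$.
For any convex function, the points of the first kind form a set of Hausdorff dimension at most $n-2$ (\cite{AAC}).
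The same bound holds for the points of the second kind, by Theorem~\ref{thm: almost Lip}.
This proves (ii).

To see that $\Sr$ is dense, it suffices, by Lemma~\ref{lem: Sigma}, to consider a point $x$ at which $\pa u(x)$ has at least two vertices.
If $B$ is a small ball centered at $x$, then $\nab u$ maps $B \setminus \Sigma$ continuously into a union of disjoint neighborhoods of these vertices.
Each neighborhood is reached, because each vertex lies in $\overline{Y}$ and $\nab v$ is continuous.
So, $B \setminus \Sigma$ is disconnected.
Hence, $\H^{n-1}(\Sigma \cap B) > 0$, and $B$ meets $\Sr$ by (ii).

\step{Step 3: Uniform estimates and transversality.}

It remains to prove (i), so let us return to the setting of Step~1.
Fix
\[
\sigma := \frac{1}{6n} \qquad\text{and}\qquad \vep := \frac{\sigma}{24}.
\]
By Theorem~\ref{thm: polytope} and the convexity of $K_i$, Proposition~\ref{prop: round} applies to $\K_i := \overline{Y} \cap \overline{B}_\rho(y_i)$.
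From \eqref{eqn: upper},
\begin{equation}
\label{eqn: U1}
|\nab v(y') - \nab v(y)| \leq C|y'-y|^{1-\vep} \qquad \forall y \in \K_i,\ \forall y' \in \R^n.
\end{equation}
From \eqref{eqn: lower}, applied at the midpoint of $y$ and $y'$,
\begin{equation}
\label{eqn: U2}
v(y') - v(y) - \nab v(y) \cdot (y'-y) \geq c|y'-y|^{2+\vep} \qquad \forall y,y' \in \K_i.
\end{equation}
It follows that $|\nab v(y') - \nab v(y)| \geq c|y'-y|^{1+\vep}$ on $\K_i$.
Therefore, $\nab u_1$ and $\nab u_2$ are H\"older continuous with exponent $1-\vep$ along $\Sigma \cap U$, and $\Sigma \cap U$ is of class $C^{1,1-\vep}$.

Next, we show that $y_2-y_1$ is not tangent to $\pa Y$ at $y_1$.
Normalize so that $y_1 = 0$, $v \geq 0$, and $v = 0$ on $[0,y_2]$.
If $y_2$ were tangent, then, for small $t > 0$, there would be a point $ty_2 + z \in \pa Y$ with $|z| \leq Ct^2$.
By \eqref{eqn: U2}, convexity, and \eqref{eqn: upper},
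\[
ct^{2+\vep} \leq v(ty_2+z) \leq (1-t)\,v\Big(\frac{z}{1-t}\Big) \leq Ct^{4-2\vep},
\]
which is false for small $t$.
Since the open segment from $y_1$ to $y_2$ misses $\overline{Y}$, the vector $y_2-y_1$ points strictly out of $Y$.
The same holds at $y_2$ for $y_1-y_2$.
By continuity, the segments $\pa u(x)$ are uniformly transversal to $\pa Y$ for $x \in \Sigma$ near $x_0$.

\step{Step 4: Approximation by smooth functions.}

Let $y_0 \in \overline{Y}$ be close to $y_1$ and $r$ be small, and assume that either $B_r(y_0) \subset Y$ or $y_0 \in \pa Y$.
We claim that there is a smooth function $w$ on $B := B_{r^{1+3\vep}}(y_0)$ such that
\begin{equation}
\label{eqn: approx}
\|v-w\|_{L^\infty(Y \cap B)} \leq Cr^{2+3\sigma} \qquad\text{and}\qquad \|D^3w\|_{L^\infty(B)} \leq Cr^{-1-5\vep},
\end{equation}
with $C$ independent of $y_0$ and $r$.
Translate so that $y_0 = 0$ and $\nab v(0) = 0$, and normalize $v(0) = 0$.
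Let $\kappa := g(0)/f(0)$, and let $\mu_\phi$ denote the Monge-Amp\`ere measure of a convex function $\phi$.
We first construct a convex function $\bar{v}$ on $\overline{B}_r$ such that
\begin{gather}
\label{eqn: vbar 1}
0 \leq \bar{v}(y) \leq C|y|^{2-\vep} + Cr^{2-3\vep}|y|, \qquad \bar{v} \geq cr^{2+\vep} \quad\text{on } \pa B_r,\\
\label{eqn: vbar 2}
|\bar{v} - v| \leq Cr^{3-3\vep} \quad\text{in } Y \cap B_r, \qquad\text{and}\qquad |\mu_{\bar{v}} - \kappa \, \d y|(B_r) \leq Cr^{n+1/2}.
\end{gather}

If $B_r \subset Y$, then $\bar{v} := v$ works, by \eqref{eqn: MA}, \eqref{eqn: U1}, and \eqref{eqn: U2}.

Suppose that $0 \in \pa Y$.
By Lemma~\ref{lem: Sigma} and Step~1, $0 \in \Sigma$, and $\pa u(0)$ is a segment that starts at the origin and is normal to $\Sigma$.
By Step~3, we can make a linear change of the variable $y$, together with the dual change of the variable $x$, after which $\pa Y$ is tangent to $\{y^n = 0\}$ at the origin and this segment points along $-e_n$.
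Here, $y = (y',y^n) \in \R^{n-1} \times \R$.
The change can be taken to preserve volume and to be uniformly bounded, together with its inverse.
In the new coordinates,
\[
B_r \cap \{ y^n > Cr^2 \} \subset B_r \cap Y \subset \{ y^n > 0 \} \qquad\text{and}\qquad |x \cdot e_n| \leq C|x|^{2-\vep} \quad\text{on } \Sigma \text{ near } 0.
\]
Points of $\overline{B}_r \cap \{y^n = 0\}$ do not belong to $Y$, so $\nab v$ maps them into $\Sigma$.
Thus, by \eqref{eqn: U1},
\[
|\pa_n v| \leq \theta := Cr^{2-3\vep} \quad\text{on}\quad \overline{B}_r \cap \{y^n = 0\}.
\]
Set
\[
\bar{v}(y) := v(y',|y^n|) + \theta|y^n|.
\]
In the upper half of $\overline{B}_r$, the function $v + \theta y^n$ is convex and nondecreasing in $y^n$.
So, $\bar{v}$ is convex.
Every point of this half ball is within $Cr^2$ of $\overline{Y}$, so \eqref{eqn: vbar 1} follows from \eqref{eqn: U1} and \eqref{eqn: U2}.
The first bound in \eqref{eqn: vbar 2} is clear.
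Off of $\{y^n = 0\}$, the measure $\mu_{\bar{v}}$ has a bounded density, which equals $\kappa + O(r^{1-\vep})$ outside of a slab of volume $Cr^{n+1}$.
On $\{y^n = 0\}$, the subgradients $p$ of $\bar{v}$ satisfy $|p'| \leq Cr^{1-\vep}$ and $|p^n| \leq 2\theta$, so this hyperplane carries mass at most $Cr^{n+1-(n+2)\vep}$.
This gives the second bound in \eqref{eqn: vbar 2}.

Now, we use the classical theory of the Dirichlet problem (\cite[Chapters~2 and 3]{F2}).
Let $h := cr^{2+\vep}/2$, with $c$ as in \eqref{eqn: vbar 1}, and $Z := \{\bar{v} < h\}$.
Then, $Z \Subset B_r$, and $\bar{v} \leq h/2$ in $B_{r^{1+2\vep}}$.
Let $w$ and $\phi$ be the convex functions on $Z$ such that
\[
\mu_w = \kappa \, \d y, \quad w|_{\pa Z} = h \qquad\text{and}\qquad \mu_\phi = |\mu_{\bar{v}} - \kappa \, \d y|, \quad \phi|_{\pa Z} = 0.
\]
The Monge-Amp\`ere measure is superadditive, so the comparison principle gives $w + \phi \leq \bar{v}$ and $\bar{v} + \phi \leq w$.
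By Alexandrov's maximum principle and \eqref{eqn: vbar 2},
\[
\|\bar{v} - w\|_{L^\infty(Z)} \leq \|\phi\|_{L^\infty(Z)} \leq Cr(r^{n+1/2})^{1/n} = Cr^{2+3\sigma} \ll h.
\]
In particular, $w \geq -h$ in $Z$, and $w \leq 3h/4$ in $B_{r^{1+2\vep}}$.
After $Z$ is normalized using John's lemma, the interior estimates of Pogorelov and Calabi bound the third derivatives of $w/h$ on $\{w \leq 3h/4\}$.
Since $Z \supset B_{r^{1+2\vep}}$, the linear part of the normalizing map has norm at most $Cr^{-1-2\vep}$.
Therefore,
\[
|D^3w| \leq Chr^{-3(1+2\vep)} \leq Cr^{-1-5\vep} \quad\text{in}\quad B_{r^{1+2\vep}}.
\]
Returning to the original coordinates, we obtain \eqref{eqn: approx} for $r$ small.

\step{Step 5: Second derivatives.}

Let $y \in \overline{Y}$ be close to $y_1$ and $t$ be small, and define $r$ by $t = r^{1+\sigma}$.
If $B_r(y) \subset Y$, apply Step~4 with center $y$ and radius $r$.
Otherwise, apply it with a center $y_0 \in \pa Y \cap B_r(y)$ and radius $r^{1-4\vep}$.
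In either case, the ball $B$ in \eqref{eqn: approx} contains $B_t(y)$.
So, if $P$ is the second order Taylor polynomial of $w$ at $y$, then
\[
\|v-P\|_{L^\infty(Y \cap B_t(y))} \leq Cr^{2+3\sigma-12\vep} + Ct^3r^{-1-5\vep} \leq Ct^2r^{\sigma/2} \leq Ct^{2+\gamma}
\]
with $\gamma := \sigma/4$.
By Campanato's characterization of H\"older spaces (\cite{Ca}), $v|_{\overline{Y}}$ is of class $C^{2,\gamma}$ near $y_1$.
The same argument applies near $y_2$.

\step{Step 6: Higher regularity.}

Suppose that, for some $j \geq 2$, $v|_{\overline{Y}}$ is of class $C^{j,\gamma}$ near $y_1$ and $y_2$.
By \eqref{eqn: MA}, $D^2v$ is positive definite up to $\pa Y$ there.
So, $\nab v$ is a $C^{j-1,\gamma}$ diffeomorphism from a neighborhood of $y_i$ in $\overline{Y}$ onto a neighborhood of $x_0$ in $\{u = u_i\}$, with inverse $\nab u_i$.
Hence, near $x_0$, $u$ is of class $C^{j,\gamma}$ up to $\Sigma$ from each side, and both $\Sigma$ and its normal field $\nab u_2 - \nab u_1$ are of class $C^{j-1,\gamma}$.
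This means that $\Sigma$ is of class $C^{j,\gamma}$.

Let $\Phi \in C^{j,\gamma}$ be a defining function for $\Sigma$ near $x_0$.
Near $y_i$,
\[
\begin{cases}
\det(D^2v) = g/(f \circ \nab v) &\text{in } Y\\
\Phi(\nab v) = 0 &\text{on } \pa Y.
\end{cases}
\]
The equation is uniformly elliptic.
The boundary condition is oblique, by Step~3, because $\nab\Phi$ is parallel to $\nab u_2 - \nab u_1$ on $\Sigma$.
Flattening $\pa Y$, taking tangential difference quotients, and applying the Schauder estimates for oblique problems (\cite[Section~6.7]{GT}), we conclude that $v|_{\overline{Y}}$ is of class $C^{j+1,\gamma}$ near $y_i$.
As $x_0 \in \Sr$ was arbitrary, (i) follows by induction on $j$.
\end{proof}

\end{document}
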